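\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\CT}{\mathcal T}
\newcommand{\sd}{\bigtriangleup}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Small families of tilings of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for any infinite countable amenable group $G$, any finite symmetric $K\subset G$ and any $\eps>0$, there is a family of at most $C(\log|K|/\eps)^{16}$ tilings of $G$, with arbitrarily well invariant shapes, such that every pair $x,kx$ ($x\in G$, $k\in K$) lies in one tile for all but an $\eps$-fraction of the family. The constant $C$ is absolute, so the F\o lner function of $G$ plays no role. Consequently, property A of a finitely generated group is always witnessed by partitions of unity of polynomial multiplicity. We also prove that passing from a finitely generated group $B$ to $\Z^s\wr B$ multiplies the dimension growth by at most $O(r^5)$. Hence the iterated wreath products $\Z\wr(\Z\wr\cdots)$ and all free solvable groups have polynomial dimension growth. For $\Z\wr(\Z\wr\Z)$ even a subexponential bound was an open problem.
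\end{abstract}

\section{Introduction}

This paper concerns the number of tilings needed to control an amenable group at every place. One tiling by F\o lner sets is good only on average, since it is of no use at the boundaries of its tiles. We ask how many tilings it takes before every place is served by most of them, or at least by one.

Ornstein and Weiss \cite{OW} showed that amenable groups can be tiled approximately by F\o lner sets. Downarowicz, Huczek and Zhang \cite{DHZ} made the tilings exact, and Glasner and Liu \cite{GL} recently obtained them continuously in every free action on a Cantor set. These results do not bound the number of tilings in our question. Random sampling with the Lov\'asz local lemma, in the spirit of \cite{BY}, gives a bound which is logarithmic in the size of a F\o lner set. However, F\o lner functions of finitely generated amenable groups can grow arbitrarily fast \cite{E}.

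If a ``place'' is a ball of radius $r$, the question is essentially that of Gromov's \emph{dimension growth}. The trivial upper bound is exponential in $r$. Polynomial \cite{D}, and even subexponential \cite{O}, dimension growth implies Yu's property A. The converse is an open question of Dranishnikov and Sapir \cite[Question 2.13]{DS}. Greb\'ik, Marks, Rozho\v n and Shinko \cite[Conjecture F]{GMRS} conjecture it for amenable groups, in a Borel form, as one half of an approach to Weiss' problem on hyperfiniteness. They single out the effect of wreath products as a key difficulty, and record that the question is open already for $\Z\wr(\Z\wr\Z)$.

\smallskip
Our first result (Theorem \ref{main}) treats all amenable groups, when a ``place'' is a pair $x,kx$ with $k\in K$. A number of tilings polynomial in $\log|K|$ and $1/\eps$ keeps every such pair together with frequency $1-\eps$. Polynomial dependence on both parameters is necessary (Remark \ref{lower}). We know of no earlier bound independent of the group. It follows that every finitely generated group with property A has $\eps$-Lipschitz partitions of unity, with uniformly bounded supports, of multiplicity $O(\eps^{-16})$. This is the Lipschitz form of the conjectured converse, with a polynomial bound.

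Our second result (Theorem \ref{wreath}) concerns balls. Polynomial and subexponential dimension growth both pass from $B$ to $\Z^s\wr B$, with no assumption on the size of the tiles in $B$. This settles the case of $\Z\wr(\Z\wr\Z)$, of all further iterates, and of free solvable groups. On the way we show that the dimension of $(\Z^k,\ell^1)$ at any fixed scale is $O(\log k)$. The behavior of this quantity is the subject of \cite[Question 3.9]{DS}.

\smallskip
The proof of the first result has three steps. We begin by giving each point a short list of labels, so that the lists of nearby points intersect. This is where the dependence on the F\o lner function disappears. Next, points of minimal norm in nested convex sets turn the lists into slowly varying probability vectors. Finally these vectors are rounded to tilings. For the second result we let several tilings compete through randomly perturbed scores, and show that where no tiling wins, a point can move in only a few directions.

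Several devices are borrowed. The recoloring in Lemma \ref{move} is a relative of the expansion move of \cite{BVZ}. Rounding by a random order is from \cite{B}, and the reduction to few orders is the argument of \cite{N}. The union bound in Lemma \ref{signs} is of the kind used in compressed sensing \cite{CT}.

\smallskip
We do not prove the conjecture on dimension growth for all amenable groups. Keeping every pair together in most tilings is weaker than keeping a whole ball together in one. Also, all our tilings are static, and we claim no Borel or continuous versions.

\section{Preliminaries}

\subsection{Basic notions}

Throughout, $G$ is an infinite countable group with unity $e$, and $\log=\log_2$. By a \emph{window} we mean a finite symmetric subset of $G$ containing $e$ and at least one other element. If $K$ is a window, a \emph{$K$-path} is a finite sequence with $x_{i+1}\in Kx_i$. The \emph{$K$-components} of a set are the classes of its points joined by $K$-paths within the set. A family of sets is \emph{uniformly bounded} if there is a finite $D\subset G$ such that $y\in Dx$ whenever $x,y$ lie in one member of the family.

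A nonempty finite set $T$ is \emph{$(K,\eps)$-invariant} if $|KT|<(1+\eps)|T|$. A \emph{tiling} is a partition of $G$ into right translates of finitely many finite sets, called shapes. A partition \emph{separates} two points if they lie in different parts.

\begin{thm}[{\cite[Theorem 4.3]{DHZ}}]\label{dhz}
If $G$ is amenable, then for any window $K$ and $\eps>0$ there is a tiling of $G$ with $(K,\eps)$-invariant shapes.
\end{thm}

The next lemma repeats the modification used in \cite[Lemma 5.1]{DHZ}.

\begin{lem}\label{merge}
Let $G$ be amenable, $K$ a window and $\eps>0$. For any uniformly bounded partition of $G$ there is a tiling with $(K,\eps)$-invariant shapes, whose tiles are unions of parts of this partition.
\end{lem}

\begin{proof}
Let a window $D$ witness uniform boundedness, and mark one point in each part. Take a tiling whose tiles $T$ satisfy $|KDT|<(1+\delta)|T|$. Replace $T$ by the union $\widetilde T$ of the parts whose marked points lie in $T$. Then
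\[
\{g:Dg\subset T\}\subset\widetilde T\subset DT .
\]
So the new sets have finitely many shapes, $|\widetilde T|\ge(1-|D|\delta)|T|$ and $|K\widetilde T|<(1+\delta)|T|$. It suffices to take $\delta$ small.
\end{proof}

\subsection{Property A and random orders}

\begin{defn}[\cite{Y}]
The group $G$ has \emph{property A} if for any window $L$ and $\eps>0$ there are a finite $F\subset G$ and nonempty finite sets $Z_x\subset Fx\times\N$ ($x\in G$) such that $|Z_x\sd Z_y|\le\eps|Z_x\cup Z_y|$ whenever $y\in Lx$.
\end{defn}

An amenable group has property A: take $Z_x=F_0^{-1}x\times\{1\}$, where $F_0$ is a F\o lner set.

If a finite set is ordered uniformly at random and $Z,Z'$ are its nonempty subsets, then
\begin{equation}\label{minhash}
\Pr(\min Z\ne\min Z')=\frac{|Z\sd Z'|}{|Z\cup Z'|}.
\end{equation}
Applying this to $\tau(x)=\min Z_x$, with $D=F^{-1}F$, we obtain the only consequence of property A that we will use.

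\begin{lem}\label{random}
Let $G$ have property A and let $L$ be a window. There is a finite $D\subset G$ such that every finite $V\subset G$ carries a random function $\tau$, with finitely many possible values, for which
\begin{enumerate}
\item $\tau(x)=\tau(y)$ implies $y\in Dx$;
\item $\Pr(\tau(x)\ne\tau(y))\le\frac14$ whenever $x,y\in V$ and $y\in Lx$.
\end{enumerate}
\end{lem}

\subsection{Dimension growth}

All our metrics take values in the nonnegative integers, and so do the scales $r\ge1$. The \emph{$r$-components} of a set are the classes of its points joined within the set by steps of length at most $r$.

\begin{defn}
For a metric space $X$, let $d_X(r)$ be the least number of colors in a coloring of $X$ such that the $r$-components of all color classes have uniformly bounded diameters. The function $d_X$ is the \emph{dimension growth} of $X$.
\end{defn}

In \cite{DS,GMRS} the same name is given to $d_X-1$. Finitely generated groups carry word metrics, and $\Z^k$ carries the $\ell^1$ metric. If $H\le G$ are finitely generated, then $d_H(r)\le d_G(cr)$ for some constant $c$.

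We will use the following standard grids. Fix $r$ and $u$. For $0\le b<u$, the \emph{$b$-th grid} cuts $\Z$ between $z-1$ and $z$ for every $z\in2r(b+u\Z)$. It divides $\Z^k$ into cubes, coordinate by coordinate. An integer is \emph{safe} for $b$ if no integer within distance $r$ of it lies across a cut of the $b$-th grid. Every integer is unsafe for exactly one $b$. In particular, taking $u=k+1$ and coloring a vector by some $b$ for which all its coordinates are safe, we get
\begin{equation}\label{trivial}
d_{\Z^k}(r)\le k+1\quad\text{for all } r.
\end{equation}

\section{Pairwise intersecting lists}

In this section $G$ has property A, $L$ is a window, $\Delta=|L|$, and $D$ is given by Lemma \ref{random}. We will give each element of $G$ a list of $O(\log^2\Delta)$ labels, so that the lists of $L$-neighbors intersect, while each label spreads only boundedly. We first work in a finite set $V\subset G$.

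Let $W=V\times\{0,1\}$. We call $V\times\{0\}$ and $V\times\{1\}$ its \emph{sides}. Join distinct vertices $(x,i),(y,j)$ by an edge whenever $y\in Lx$. All degrees are smaller than $2\Delta$, so we can fix a proper coloring $c_0$ of $W$ with $2\Delta$ colors. Let $\Lambda$ be a set of $16\Delta$ further colors. A coloring $c$ of $W$ is \emph{admissible} if
\begin{itemize}
\item $c(w)\in\Lambda\cup\{c_0(w)\}$ for every $w\in W$, and
\item $y\in Dx$ whenever $(x,i)$ and $(y,j)$ are joined by a monochromatic path.
\end{itemize}
For example, $c_0$ is admissible.

\begin{lem}\label{move}
For any admissible $c$ and any $A\subset W$ there is a random admissible coloring $c'$, equal to $c$ outside $A$, under which each edge with both ends in $A$ is monochromatic with probability at least $\frac12$.
\end{lem}

\begin{proof}
Take $\tau$ from Lemma \ref{random} and put $\tau(x,i)=\tau(x)$. Give the possible values of $\tau$ independent uniform colors from $\Lambda$. The \emph{proposed} color of $w\in A$ is the color of $\tau(w)$. Call $w$ \emph{spoiled} if its proposed color equals either the $c$-color of a neighbor outside $A$, or the proposed color of a neighbor in $A$ with a different value of $\tau$. This has probability at most $2\Delta/(16\Delta)=\frac18$. Let $c'(w)=c_0(w)$ if $w\in A$ is spoiled, and let $c'(w)$ be the proposed color for the other $w\in A$.

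Since $c_0$ is proper, every monochromatic edge has its color in $\Lambda$. If one of its ends is in $A$, then this end is not spoiled, so the other end is in $A$ and has the same value of $\tau$. Thus a monochromatic path either avoids $A$, or lies in $A$ with $\tau$ constant along it. So $c'$ is admissible. An edge inside $A$ is monochromatic with probability at least $1-\frac14-\frac28=\frac12$.
\end{proof}

\begin{lem}\label{split}
Let $H$ be a set of edges running between the two sides. There are $64$ admissible colorings such that the edges of $H$ which are monochromatic under none of them can be divided into sets $H^0,H^1$ with
\[
\deg_{H^i}(w)\le\tfrac1{16}\deg_H(w)\quad\text{for every $w$ on side } i\quad(i=0,1).
\]
\end{lem}

\begin{proof}
For an edge set $J$ and $A\subset W$, let $e_J(A)$ count the edges of $J$ with both ends in $A$. Put $J_1=H$. Given $J_l$, choose an admissible coloring which maximizes the number of monochromatic edges in $J_l$. Let $u_l(w)$ be the number of these edges at $w$, and remove them to obtain $J_{l+1}$.

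Apply Lemma \ref{move} to this coloring and a set $A$. We lose at most $\sum_{w\in A}u_l(w)$ monochromatic edges, namely those meeting $A$. In their place we obtain, on average, at least $\frac12e_{J_l}(A)$. By maximality,
\[
e_{J_l}(A)\le2\sum_{w\in A}u_l(w).
\]
Put $J=J_{65}$ and sum over $l=1,\dots,64$. Since $J\subset J_l$ and $\sum_lu_l(w)\le\deg_H(w)$, we get
\[
2e_J(A)\le\tfrac1{16}\sum_{w\in A}\deg_H(w)\qquad\text{for every }A\subset W.
\]
Hence every nonempty $A$ contains a vertex $w$ with at most $\frac1{16}\deg_H(w)$ edges of $J$ leading into $A$. Starting from $A=W$, remove such vertices one at a time, and assign each edge of $J$ to the end which is removed first. Let $H^i$ consist of the edges assigned to vertices on side $i$.
\end{proof}

Iterating the lemma directly would double the number of edge sets at each step. We avoid this by merging the sets which have the same degree bounds.

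\begin{thm}\label{lists}
There is a number $n\le64(\log\Delta+2)^2$, a set $\Sigma$ with $|\Sigma|\le9\Delta n$, and sets $A(x)\subset\Sigma$ $(x\in G)$ such that
\begin{enumerate}
\item $|A(x)|\le n$ for every $x$;
\item $A(x)\cap A(y)\ne\emptyset$ whenever $y\in Lx$;
\item if $x,y$ lie in one $L$-component of $\{z:\sigma\in A(z)\}$ for some $\sigma\in\Sigma$, then $y\in Dx$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a finite $V$, and let $H_{0,0}$ consist of all edges between the two sides of $W$. We define edge sets $H_{i,j}$ by induction on $i+j$. Apply Lemma \ref{split} separately to each set already defined, and put
\[
H_{i,j}=H_{i-1,j}^0\cup H_{i,j-1}^1,
\]
omitting terms with a negative index. By induction, the degrees of $H_{i,j}$ are at most
\[
\Delta\,2^{i+j}16^{-i}\ \text{ on side }0,\qquad \Delta\,2^{i+j}16^{-j}\ \text{ on side }1.
\]
Indeed, each of the two terms contributes at most half of each bound. The product of the two bounds equals $\Delta^24^{-(i+j)}$. So if $i+j>h=\lfloor\log\Delta\rfloor$, one of them is smaller than $1$, and $H_{i,j}$ is empty.

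The pairs with $i+j\le h$ provide $T=32(h+1)(h+2)$ admissible colorings $c_1,\dots,c_T$, and every edge of $H_{0,0}$ is monochromatic under one of them. Put $n=2T$, let $\Sigma$ be the product of $\{1,\dots,T\}$ with the set of $18\Delta$ colors, and define
\[
A(x)=\{(l,c_l(x,i)):1\le l\le T,\ i=0,1\}.
\]
Conditions (1) and (2) hold within $V$. An $L$-path along which a label $(l,\lambda)$ persists lifts to a path in $W$ which is monochromatic under $c_l$. This gives (3) within $V$.

None of $n,\Sigma,D$ depends on $V$, and a violation of (1)--(3) is witnessed by finitely many points. Let $V$ increase to $G$ and pass to a pointwise convergent subsequence of the assignments $x\mapsto A(x)$.
\end{proof}

\section{The construction of a small family of tilings}

Nearby lists are only known to share one label. In this section we first convert them into probability vectors which nearly coincide at neighboring points, and then we round these vectors to partitions.

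\begin{lem}\label{smooth}
Let $K$ be a window, $R\ge2$, and let $A(x)$ be the lists of Theorem \ref{lists} for $L=K^{2R+1}$. There are probability vectors $P_x$ on $\Sigma$ such that
\begin{enumerate}
\item $P_x$ is supported on $\bigcup_{z\in K^Rx}A(z)$;
\item $\sum_\sigma\sqrt{P_x(\sigma)}\le n\sqrt R$;
\item $\|P_x-P_y\|_1\le4\sqrt{2\ln n/(R-1)}$ whenever $y\in Kx$.
\end{enumerate}
\end{lem}

\begin{proof}
For $0\le j\le R$, let $C_j(x)$ be the convex hull of the indicator vectors of the lists $A(z)$, $z\in K^jx$. Let $q_j(x)$ be its point of least Euclidean norm, and $N_j(x)=\|q_j(x)\|_2^2$. Any two of these lists intersect, so
\[
1\le N_R(x)\le\dots\le N_0(x)\le n .
\]
The unit vector $u_j(x)=q_j(x)/\|q_j(x)\|_2$ is nonnegative, and $\|u_j(x)\|_1\le n$. Define
\[
P_x(\sigma)=\frac1{R-1}\sum_{j=1}^{R-1}u_j(x)(\sigma)^2 .
\]
Condition (1) is clear. Condition (2) follows from $\sqrt{P_x(\sigma)}\le(R-1)^{-1/2}\sum_ju_j(x)(\sigma)$.

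Let $y\in Kx$, $1\le j\le R-1$, and $\beta_j=\ln\bigl(N_{j-1}(x)/N_{j+1}(x)\bigr)$. Both $C_j(x)$ and $C_j(y)$ contain $C_{j-1}(x)$ and are contained in $C_{j+1}(x)$. Therefore, if $q$ is either $q_j(x)$ or $q_j(y)$, then
\[
\|q\|_2^2\le N_{j-1}(x)\qquad\text{and}\qquad\langle q,q_{j+1}(x)\rangle\ge N_{j+1}(x).
\]
The second inequality holds because $q_{j+1}(x)$ is the point of $C_{j+1}(x)$ nearest to the origin. It follows that $u=q/\|q\|_2$ satisfies $\langle u,u_{j+1}(x)\rangle\ge e^{-\beta_j/2}$, so $\|u-u_{j+1}(x)\|_2^2\le\beta_j$. Thus $\|u_j(x)-u_j(y)\|_2\le2\sqrt{\beta_j}$, and the coordinatewise squares of these two vectors differ by at most $4\sqrt{\beta_j}$ in $\ell^1$. Since $\sum_j\beta_j\le2\ln n$, the Cauchy--Schwarz inequality gives (3).
\end{proof}

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $G$ have property A, let $K$ be a window and $\eps\in(0,1)$. Then for some
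\[
t\le C\Bigl(\frac{\log|K|}{\eps}\Bigr)^{16}
\]
there are $t$ uniformly bounded partitions of $G$ such that any two points $x\in G$, $y\in Kx$ are separated by at most $\eps t$ of them.

If $G$ is amenable, then for any window $K'$ and $\eps'>0$ the partitions can be taken, with the same $t$, to be tilings with $(K',\eps')$-invariant shapes.
\end{thm}

\begin{proof}
Put $\kappa=\log|K|\ge1$ and $\eta=\eps/8$. All implied constants below are absolute. For $L=K^{2R+1}$ we have $\log\Delta\le(2R+1)\kappa$, hence $n=O(R^2\kappa^2)$ and $\log|\Sigma|=O(R\kappa)$. We can therefore choose
\[
R=O\bigl(\eps^{-2}\log(2\kappa/\eps)\bigr)
\]
so that the right side of Lemma \ref{smooth}(3) is at most $\eta$.

Let $M=\lceil Rn^2/\eta^2\rceil$ and
\[
S(x)=\{(\sigma,l):\sigma\in\Sigma,\ 1\le l\le\lfloor MP_x(\sigma)\rfloor\}\subset\Sigma\times\{1,\dots,M\}.
\]
By Lemma \ref{smooth}(2), the mass lost in rounding is at most
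\[
\sum_\sigma\min\{P_x(\sigma),1/M\}\le\sum_\sigma\sqrt{P_x(\sigma)/M}\le\eta .
\]
Hence $(1-\eta)M\le|S(x)|\le M$, and $|S(x)\sd S(y)|\le3\eta M$ for $y\in Kx$. By \eqref{minhash}, a random order on $\Sigma\times\{1,\dots,M\}$ gives $S(x)$ and $S(y)$ different minima with probability at most $3\eta/(1-\eta)\le\eps/2$.

Take $t=\lceil13M\eps^{-1}\ln(|\Sigma|+1)\rceil$ independent random orders. By Chernoff's inequality, a given pair $(S(x),S(y))$ has different minima in more than $\eps t$ of them with probability at most $e^{-\eps t/6}$. Although $G$ is infinite, there are at most $(|\Sigma|+1)^{2M}$ distinct pairs $(S(x),S(y))$, and $(|\Sigma|+1)^{2M}e^{-\eps t/6}<1$. So we can fix $t$ orders which work for all $x\in G$, $y\in Kx$ simultaneously. Their number is
\[
t=O(Rn^2\eps^{-3}\cdot R\kappa)=O(R^6\kappa^5\eps^{-3})=O\bigl((\kappa/\eps)^{16}\bigr).
\]

For each order let $f(x)\in\Sigma$ be the first coordinate of $\min S(x)$, and partition $G$ into the $K$-components of the level sets of $f$. Points $x$ and $y\in Kx$ with equal minima are not separated. If $f=\sigma$ along a $K$-path $(x_i)$, then by Lemma \ref{smooth}(1) there are $z_i\in K^Rx_i$ with $\sigma\in A(z_i)$. These form an $L$-path, so by Theorem \ref{lists}(3) all the $x_i$ lie in $K^RDK^Rx_0$. The partition is therefore uniformly bounded.

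The last assertion follows from Lemma \ref{merge}, because uniting parts separates no new pairs.
\end{proof}

\begin{cor}
Let $G$ have property A and be generated by a window $K$. For every $\eps\in(0,1)$ there are a finite $F\subset G$ and probability vectors $p_x$ supported in $Fx$ $(x\in G)$, such that $\|p_x-p_y\|_1\le\eps$ for $y\in Kx$, and each $p_x$ has $O_K(\eps^{-16})$ nonzero entries.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $\eps/2$ and mark a point in each part of each partition. Let $p_x$ be the average of the point masses at the marked points of the $t$ parts containing $x$.
\end{proof}

\begin{rem}\label{lower}
The exponent $16$ has not been optimized, but it cannot be replaced by a number smaller than $1$. Let $G=\Z^d$, $K=\{-1,0,1\}^d$ and $\eps<\frac12$, and let $\CT_1,\dots,\CT_t$ be partitions as in Theorem \ref{main}. For $i\le u=\min\{t,d\}$, let $f_i$ be the multilinear interpolation of the indicator of the union of those parts of $\CT_i$ which meet $\{x_i\le0\}$. Then $f_i=1$ for $x_i\le0$, and $f_i=0$ for large $x_i$. By the Poincar\'e--Miranda theorem, all the $f_i$ equal $\frac12$ at some point $z$. Choose two vertices of a unit cube containing $z$ independently, according to the interpolation weights. They differ by an element of $K$, and each $\CT_i$ ($i\le u$) separates them with probability at least $\frac12$. So $\eps t\ge u/2$. This forces $u=d$ and $t\ge\log_3|K|/(2\eps)$.
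\end{rem}

\section{Dimension growth of wreath products}

We now pass from pairs to balls. The main step, Lemma \ref{key}, colors a part of the space with few colors, and leaves a remainder in which each point has only a few directions available. It rests on a property of random signs.

Let $\Omega$ be a set of $N$ \emph{symbols}. Suppose we are given signs $g_c(a,\omega)=\pm1$, for $1\le c\le m$, $1\le a\le t$ and $\omega\in\Omega$. For a tuple $\pi=(\pi_1,\dots,\pi_m)$ of probability vectors on $\{1,\dots,t\}$, define
\[
E_\pi(\omega)=\frac1m\sum_c\sum_a\pi_c(a)g_c(a,\omega),\qquad
v_\pi=\frac1m\sum_c\bigl(1-\|\pi_c\|_2^2\bigr),
\]
\[
C_\pi(\sigma,\omega)=\frac1m\sum_c\Cov_{\pi_c}\bigl(g_c(\cdot,\sigma),g_c(\cdot,\omega)\bigr).
\]

\begin{defn}
A symbol $\omega$ is \emph{$\delta$-exceptional} for $\pi$ if $|E_\pi(\omega)|>\delta$, or if for some symbol $\sigma$ (possibly $\sigma=\omega$)
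\begin{equation}\label{badpair}
|C_\pi(\sigma,\omega)-v_\pi\mathbf 1_{\sigma=\omega}|>\delta .
\end{equation}
\end{defn}

\begin{lem}\label{signs}
If $m\ge32\delta^{-2}\ln(2Nt)$, then the signs can be chosen so that every $\pi$ has fewer than $3m$ symbols which are $\delta$-exceptional.
\end{lem}

\begin{proof}
Choose the signs independently and uniformly.

Suppose that some $\pi$ has $m$ distinct symbols $\omega_l$ with $|E_\pi(\omega_l)|>\delta$. By averaging, there are signs $\theta_l$ and indices $a_c$ with
\[
\sum_{c,l}\theta_l\,g_c(a_c,\omega_l)>\delta m^2 .
\]
There are at most $(2Nt)^m$ choices of the $\omega_l,\theta_l,a_c$. By Hoeffding's inequality, each gives this event with probability at most $e^{-\delta^2m^2/2}$.

For $a\ne b$ put
\[
Z_c^{a,b}(\sigma,\omega)=\tfrac12\bigl(g_c(a,\sigma)-g_c(b,\sigma)\bigr)\bigl(g_c(a,\omega)-g_c(b,\omega)\bigr)-\mathbf 1_{\sigma=\omega},
\]
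and put $Z_c^{a,a}=0$. Then $|Z_c^{a,b}|\le2$ and
\[
C_\pi(\sigma,\omega)-v_\pi\mathbf 1_{\sigma=\omega}=\frac1m\sum_c\sum_{a,b}\pi_c(a)\pi_c(b)Z_c^{a,b}(\sigma,\omega).
\]
Suppose that, for some $\pi$, at least $2m$ symbols $\omega$ occur in pairs satisfying \eqref{badpair}. We can then greedily choose $m$ such pairs $(\sigma_l,\omega_l)$, with $\omega_l$ occurring in none of the earlier pairs. By averaging, there are signs $\theta_l$ and indices $a_c,b_c$ with
\[
\sum_{c,l}\theta_l\,Z_c^{a_c,b_c}(\sigma_l,\omega_l)>\delta m^2 .
\]
There are at most $(2Nt)^{2m}$ choices of all these data. For a fixed choice, the summands, ordered by $c$ and then by $l$, are martingale differences. Indeed, the signs $g_c(\cdot,\omega_l)$ have not been used before, and the summand has mean zero given all the other signs. Azuma's inequality bounds the probability by $e^{-\delta^2m^2/8}$.

The total probability of the two suppositions is at most $2(2Nt)^{2m}e^{-\delta^2m^2/8}\le2(2Nt)^{-2m}<1$.
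\end{proof}

\begin{lem}\label{key}
There is an absolute constant $C_1$ with the following property. Let $X$ be a metric space, $q\ge2$, and let $\phi:X\to(\Z/q\Z)^n$ be such that $\phi(x)$ and $\phi(y)$ differ in at most $r$ coordinates whenever $\dist(x,y)\le r$. Suppose that $t=d_X(401rn)$ is finite. Then there are an integer
\[
m\le C_1r^4\ln(2nqt),
\]
a set $Y\subset X$, and sets $I(x)\subset\{1,\dots,n\}$ with $|I(x)|<3m$ $(x\in Y)$, such that
\begin{enumerate}
\item $d_{X\setminus Y}(r)\le m$;
\item if $x,y\in Y$, $\dist(x,y)\le r$ and $\phi_i(x)\ne\phi_i(y)$, then $i\in I(x)\cup I(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U_1,\dots,U_t$ be the color classes witnessing $d_X(401rn)=t$. Put
\[
\lambda=\frac1{100r^2},\qquad\delta=\frac\lambda{20},\qquad m=\lceil32\delta^{-2}\ln(2nqt)\rceil .
\]
Take signs from Lemma \ref{signs} for $\Omega=\{1,\dots,n\}\times\Z/q\Z$, and define the \emph{scores}
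\[
s_c(a,x)=\sum_{i=1}^ng_c\bigl(a,(i,\phi_i(x))\bigr)-\frac{\dist(x,U_a)}{100r}.
\]
A step of length at most $r$ changes any score by at most $3r$.

We say that $a$ \emph{wins round $c$} at $x$ if $s_c(a,x)$ exceeds all other scores $s_c(a',x)$ by more than $6r$. Let $Y$ be the set of points at which no round has a winner. Color each $x\notin Y$ by the first round which has a winner at $x$. Two points of color $c$ at distance at most $r$ have the same winner $a$. The winner at $x$ has score at least $-n$, because $x$ lies in one of the classes. So $\dist(x,U_a)\le200rn$. A monochromatic $r$-component therefore stays within distance $200rn$ of a single $401rn$-component of some $U_a$. This proves (1).

For $x\in Y$ let $\pi^x_c(a)$ be the probability vector proportional to $e^{\lambda s_c(a,x)}$. We write $E_x,C_x,v_x$ for the quantities associated with $\pi^x=(\pi^x_c)_c$. The two highest scores in each round differ by at most $6r$, and $e^{6r\lambda}<2$. Hence all entries of $\pi_c^x$ are at most $\frac23$, and
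\[
v_x\ge\tfrac13 .
\]
Let $I(x)$ be the set of first coordinates of the symbols which are $\delta$-exceptional for $\pi^x$.

Take $x,y,i$ as in (2), and assume $i\notin I(x)$. Let $\Omega^+$ and $\Omega^-$ consist of the symbols $(j,\phi_j(y))$ and $(j,\phi_j(x))$, respectively, for those $j$ at which $\phi(x)$ and $\phi(y)$ differ. These sets are disjoint and have at most $r$ elements each. The symbol $\omega=(i,\phi_i(y))$ lies in $\Omega^+$ and is not exceptional for $\pi^x$. We have
\[
h_c(a):=s_c(a,y)-s_c(a,x)=\sum_{\sigma\in\Omega^+}g_c(a,\sigma)-\sum_{\sigma\in\Omega^-}g_c(a,\sigma)+\rho(a),
\]
where $|\rho|\le\frac1{100}$ and $|h_c|\le3r$.

For $0\le z\le1$, let $\psi_c(z)$ be the mean of $g_c(\cdot,\omega)$ under the probability vector proportional to $\pi^x_ce^{z\lambda h_c}$. This vector passes from $\pi_c^x$ to $\pi_c^y$. Differentiating,
\[
\psi_c'(0)=\lambda\Cov_{\pi^x_c}\bigl(g_c(\cdot,\omega),h_c\bigr).
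\]
The second derivative $\psi_c''(z)$ is $\lambda^2$ times the mean of $(g-\bar g)(h_c-\bar h_c)^2$, where $g=g_c(\cdot,\omega)$ and bars denote means under the same vector. So $|\psi_c''|\le18\lambda^2r^2$. Averaging Taylor's formula over $c$, we obtain
\begin{align*}
E_y(\omega)-E_x(\omega)
&\ge\lambda\Bigl(\sum_{\sigma\in\Omega^+}C_x(\sigma,\omega)-\sum_{\sigma\in\Omega^-}C_x(\sigma,\omega)-\tfrac1{100}\Bigr)-9\lambda^2r^2\\
&\ge\lambda\Bigl(v_x-2r\delta-\tfrac1{100}-\tfrac9{100}\Bigr)>\frac\lambda5=4\delta .
\end{align*}
Since $|E_x(\omega)|\le\delta$, we conclude that $E_y(\omega)>\delta$. Thus $i\in I(y)$.
\end{proof}

\begin{thm}\label{lattice}
There is an absolute constant $C_2$ such that $d_{\Z^k}(r)\le C_2r^4\log(2kr)$ for all $k$ and $r$.
\end{thm}

\begin{proof}
Apply Lemma \ref{key} with $n=k$, $q=r+1$, and $\phi$ the reduction modulo $q$. By \eqref{trivial}, $t\le k+1$. Take $u=3m$ grids, and color $x\in Y$ by an index $b$ for which all the $x_i$ with $i\in I(x)$ are safe.

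Let $x,y\in Y$ have color $b$ and distance at most $r$. If $x_i\ne y_i$, then $\phi_i(x)\ne\phi_i(y)$, so one of $x_i,y_i$ is safe for $b$. Hence $x$ and $y$ lie in one cube of the $b$-th grid. Together with the colors on the complement of $Y$, we have used at most $4m$ colors.
\end{proof}

For wreath products we will use Lemma \ref{key} at all scales at once. It bounds the number of colors at one scale by the logarithm of that number at a much larger scale, and this removes the dependence on the size of the tiles in the base.

An element of $\Z^s\wr B$ is a pair $(f,b)$, where $f:B\to\Z^s$ is finitely supported and $b\in B$. We use the usual left-invariant word metric: one step either multiplies $b$ on the right by a generator of $B$, or changes one coordinate of $f(b)$ by $\pm1$.

\begin{thm}\label{wreath}
For every finitely generated group $B$ and every $s\ge1$ there is a constant $C_3$ such that
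\[
d_{\Z^s\wr B}(r)\le C_3\,r^5\,d_B(r)\qquad\text{for all } r.
\]
\end{thm}

\begin{proof}
For nonempty finite sets $Q\subset P\subset B$, let
\[
X=X_{Q,P}=\{(f,b):b\in Q,\ f=0\text{ outside }P\},
\]
with the metric inherited from $\Z^s\wr B$. We claim that $d_X(r)\le C_3r^5$ for all $r$, where $C_3$ does not depend on $Q$ or $P$.

The map $(f,b)\mapsto f$ from $X$ to $(\Z^s)^P$ is $1$-Lipschitz, and the preimages of sets of bounded diameter have uniformly bounded diameters. By \eqref{trivial}, $d_X\le s|P|+1$ at all scales. Hence
\[
\Gamma=\sup_r\,d_X(r)/r^5
\]
is finite, and $\Gamma\ge1$.

Fix $r$ and let $\beta$ be the size of a ball of radius $2r$ in $B$. Choose $\chi:B\to\{1,\dots,\beta\}$ which is injective on every ball of radius $r$ (a greedy coloring will do). Put $n=s\beta$, $q=r+1$, and
\[
\phi_{(l,j)}(f,b)=\sum_{p:\ \chi(p)=l}f(p)_j\ \bmod q\qquad(1\le l\le\beta,\ 1\le j\le s).
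\]
Suppose $(f,b)$ and $(f',b')$ are at distance at most $r$. Then $\|f-f'\|_1\le r$, so Lemma \ref{key} applies. Moreover, if $f(p)_j\ne f'(p)_j$, then $p$ is within distance $r$ of both $b$ and $b'$. In this case the coordinate $(\chi(p),j)$ of $\phi$ changes as well, since only one term of its sum changes, by a nonzero amount of size at most $r$.

Take $Y,m,I$ from Lemma \ref{key}, and take $u=3m$ grids. For $x=(f,b)\in Y$, fewer than $3m$ pairs $(p,j)$ satisfy $\dist(p,b)\le r$ and $(\chi(p),j)\in I(x)$. Color $x$ by a grid for which $f(p)_j$ is safe for all these pairs. If two points of $Y$ at distance at most $r$ have the same color, then every coordinate $f(p)_j$ in which they differ is safe at one of them. So along a monochromatic $r$-component, $f$ stays in one cube of $(\Z^s)^P$. We conclude that
\[
d_X(r)\le4m\le4C_1r^4\ln\bigl(2n(r+1)\,d_X(401rn)\bigr).
\]
Now $d_X(401rn)\le\Gamma(401rn)^5$, and $n$ grows at most exponentially with $r$. Thus $d_X(r)\le c\,r^5(1+\ln\Gamma)$, where $c$ depends only on $s$ and on the number of generators of $B$. Taking the supremum over $r$ gives
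\[
\Gamma\le c\,(1+\ln\Gamma).
\]
This bounds $\Gamma$ in terms of $c$ alone, and proves the claim.

Finally, fix $r$ and a coloring of $B$ witnessing $d_B(r)$. For each monochromatic $r$-component $Q$, let $P$ be its $r$-neighborhood. The set $\{(f,b):b\in Q\}$ is the disjoint union of left translates of $X_{Q,P}$, one for each value of $f$ outside $P$. Color each of these translates using the claim. As $Q$ varies, they fall into finitely many isometry classes, so we can do this with a common bound on the diameters of the components.

Give $(f,b)$ the pair consisting of the color of $b$ and the color just defined. A step of length at most $r$ between points with the same pair of colors keeps $b$ in $Q$ and changes $f$ only within $P$. So it stays in one translate, and the monochromatic $r$-components are uniformly bounded. This coloring uses at most $C_3r^5d_B(r)$ colors.
\end{proof}

\begin{cor}
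The groups $\Z\wr(\Z\wr\Z)$, $\Z\wr(\Z\wr(\Z\wr\Z)),\dots$, and all finitely generated free solvable groups, have polynomial dimension growth.
\end{cor}

\begin{proof}
For the wreath products, iterate Theorem \ref{wreath}. By the Magnus embedding theorem \cite{M}, the free solvable group of rank $s$ and derived length $l+1$ is a subgroup of $\Z^s\wr B$, where $B$ is free solvable of rank $s$ and derived length $l$. The second assertion follows by induction on $l$.
\end{proof}

\end{document}
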